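\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\hk}{\hat\kappa}

\begin{document}

\title{Uniform Local Law for the Free Additive Convolution}
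\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be arbitrary $N\times N$ Hermitian matrices and let $U$ be Haar unitary. We prove that the Stieltjes transform of the spectral distribution of $A+UBU^*$ is within $O(1/(N\eta))$ of that of the free additive convolution, at every $z=E+\ii\eta$ with $\eta>0$. The two distribution functions differ by $O(\sqrt{\log N}/N)$ at any given point and by $O(\log N/N)$ uniformly. All three orders are optimal. The estimates have exponential tails and absolute constants, so they hold equally in the bulk, at edges and cusps, and near atoms. The same results hold for real symmetric matrices and Haar orthogonal $U$.
\end{abstract}

\maketitle

{\footnotesize\noindent\textit{Keywords}: Free convolution, subordination, local law, eigenvalue rigidity

\noindent\textit{AMS Subject Classification (2010)}: 46L54, 60B20}

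\section{Introduction}

The free additive convolution of two probability measures is the law of the sum of two free self-adjoint variables. It enters random matrix theory through a theorem of Voiculescu~\cite{Voi}; see also~\cite{PV}. If $A$ and $B$ are large Hermitian matrices with spectral distributions $\mu_A$ and $\mu_B$, and $U$ is Haar unitary, then the spectral distribution of $H=A+UBU^*$ is close to $\mu_A\boxplus\mu_B$. In this paper we determine the accuracy of this approximation, with no assumption on $A$ and $B$.

A \emph{local law} compares the Stieltjes transforms of the two measures at a small distance $\eta$ from the real axis. Kargin reached the scale $(\log N)^{-1/2}$ in~\cite{Kar1} and, under a smoothness condition, $N^{-1/7}$ in~\cite{Kar2}. Bao, Erd\H{o}s and Schnelli~\cite{BES1} proved that the subordination equations are stable in the \emph{regular bulk}, where the limiting density is positive and finite. There they obtained the error $N^{\varepsilon}/(N\eta^{3/2})$ for $\eta\gg N^{-2/3}$. They later reached $\eta\gg N^{-1}$~\cite{BES2} and the error $N^\varepsilon/(N\eta)$~\cite{BES3}, still in the regular bulk. In~\cite{BES4} they extended this bound to the extreme edges. That result requires $\mu_A$ and $\mu_B$ to be within L\'evy distance $N^{-1+\varepsilon}$ of fixed densities, each supported on one interval with power law behavior at the edge. Under such assumptions the Kolmogorov distance is at most $N^{-1+\varepsilon}$.

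These are the closest earlier results. Their proofs invert the linearized subordination equations, and so depend on the local shape of the density. They do not cover cusps, which can occur~\cite{Mor}, nor points where the density blows up, nor spectra without a limiting profile. For general spectra, concentration around the mean is known at rate $N^{-1/2}$ for the distribution function~\cite{Cha,Kar1}, and at rate $N^{-2/3}$ in Wasserstein distance for bounded matrices~\cite{MM}.

Our first result, Theorem~\ref{thm:local}, gives the error $1/(N\eta)$ for all $A$, $B$ and $z$, with no factor $N^\varepsilon$ or $\log N$. Our second result, Theorem~\ref{thm:rate}, bounds the Kolmogorov distance by $C\log N/N$. Both improve on the earlier bounds even in the regular bulk.

The proof compares $\log\det(z-H)$ with the critical value of an explicit function whose critical point is the pair of subordination functions. We reveal the columns of $U$ one at a time. Each column is removed by a Schur complement, which leaves a problem of the same type in one dimension less, and the critical value moves almost like a martingale. We never invert the linearized equations. Instead, we move a bounded number of eigenvalues off the real axis, which costs only $O(1)$. An approximate solution of the subordination equations is then an \emph{exact} solution for a slightly different position of these eigenvalues. This backward form of stability, Lemma~\ref{lem:stab}, holds everywhere in the spectrum.

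Several ingredients have antecedents. The column decomposition of Haar measure is from~\cite{DS}. It was applied to this model in~\cite{BES2}, and to factorize the characteristic polynomial of a Haar unitary in~\cite{BHNY}. Following an explicit flow of the spectral parameter is the idea of the method of characteristics~\cite{HL,SW}. Lemma~\ref{lem:crit} combines the fixed point approach of~\cite{BB} with a variant of the continuity estimates of~\cite{BV}. Lemma~\ref{lem:JN} is the stopping time argument of John and Nirenberg~\cite{JN}.

\subsection{Notation}
The letters $C$ and $c$, and the constants implicit in $O(\cdot)$, are absolute and may change from line to line. We write $f\sim g$ if $cg\le f\le Cg$. The open unit disc is $\D$ and the upper half-plane is $\C^+$. The trace is $\Tr$, the normalized trace is $\tr$, and $\|\cdot\|$ is the operator norm. Logarithms are principal, and $\Tr\log S$ is the sum of the logarithms of the eigenvalues of $S$. Identities between non-vanishing determinants are lifted to their logarithms by continuity. For a unit vector $u$ we write $S_u:=u^*Su$ and $S_u^\circ:=S_u-\tr S$.

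\section{Main results}

\subsection{Free additive convolution}
For a probability measure $\mu$ on $\R$ let $m_\mu(z):=\int(x-z)^{-1}\dd\mu(x)$, $z\in\C^+$. The following is the only fact from free probability that we use.

\begin{proposition}[\cite{BB,CG}]\label{prop:sub}
For any probability measures $\mu_A,\mu_B$ on $\R$ there are unique analytic functions $\omega_A,\omega_B:\C^+\to\C^+$ such that $\Im\omega_A(z),\Im\omega_B(z)\ge\Im z$, both $\omega_A(\ii\eta)/(\ii\eta)$ and $\omega_B(\ii\eta)/(\ii\eta)$ tend to $1$ as $\eta\to\infty$, and
\begin{equation}\label{eq:sub}
m_{\mu_A}(\omega_B(z))=m_{\mu_B}(\omega_A(z))=-\frac1{\omega_A(z)+\omega_B(z)-z}\,.
\end{equation}
The common value in~\eqref{eq:sub} is $m_{\mu_A\boxplus\mu_B}(z)$.
\end{proposition}

\subsection{Local law and convergence rate}
Let $N\ge2$. In the \emph{unitary case}, $A$ and $B$ are deterministic $N\times N$ Hermitian matrices and $U$ is Haar distributed on $U(N)$. In the \emph{orthogonal case}, they are real symmetric and $U$ is Haar distributed on $O(N)$. All statements cover both cases. Set
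\[
H:=A+UBU^*,\qquad G(z):=(H-z)^{-1},\qquad m_H(z):=\tr G(z).
\]
Let $\mu_A,\mu_B,\mu_H$ be the empirical spectral distributions, and let $F_H$ and $F$ be the distribution functions of $\mu_H$ and $\mu_A\boxplus\mu_B$.

\begin{theorem}[Local law]\label{thm:local}
There are absolute constants $C,c>0$ such that, for all $N$, $A$, $B$, every $z=E+\ii\eta\in\C^+$, every deterministic matrix $D$ with $\|D\|\le1$, and all $\xi\ge0$,
\[
\P\Big(\Big|\tr D\Big(G(z)-\frac1{A-\omega_B(z)}\Big)\Big|>\frac{\xi}{N\eta}\Big)\le C\ee^{-c\xi}.
\]
In particular,
\[
\P\Big(|m_H(z)-m_{\mu_A\boxplus\mu_B}(z)|>\frac{\xi}{N\eta}\Big)\le C\ee^{-c\xi}.
\]
\end{theorem}

\begin{theorem}[Convergence rate]\label{thm:rate}
There are absolute constants $C,c>0$ such that, for all $N$, $A$, $B$ and $\xi\ge0$,
\begin{align}
\P\Big(\sup_{E\in\R}|F_H(E)-F(E)|>\frac{C\log N+\xi}{N}\Big)&\le\ee^{-c\xi},\label{eq:sup}\\
\sup_{E\in\R}\P\Big(|F_H(E)-F(E)|>\frac{\xi\sqrt{\log N}}{N}\Big)&\le C\ee^{-c\xi}.\label{eq:point}
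\end{align}
\end{theorem}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$. Put $\gamma_j:=\inf\{E:F(E)\ge j/N\}$, so that $\gamma_j=-\infty$ for $j\le0$ and $\gamma_j=+\infty$ for $j>N$.

\begin{corollary}\label{cor:rigid}
Let $\xi\ge0$ and $L:=\lceil C\log N+\xi\rceil$. With probability at least $1-\ee^{-c\xi}$,
\[
\gamma_{j-L}\le\lambda_j\le\gamma_{j+L}\quad\text{for all }j,\qquad
|m_H(z)-m_{\mu_A\boxplus\mu_B}(z)|\le\frac{\pi L}{N\Im z}\quad\text{for all }z\in\C^+.
\]
\end{corollary}

This follows from~\eqref{eq:sup}, the definition of $\gamma_j$, and integration by parts. It sharpens Theorem~2.8 and Corollary~2.9 of~\cite{BES1} and removes all their hypotheses.

\begin{remark}[Optimality]
None of the three orders can be lowered. Let $A=B$ have eigenvalues $\pm1$ with equal multiplicities, and let $U$ be unitary. Then the eigenvalues of $H$ are $\pm2\sqrt{t_j}$, where the $t_j$ form a Jacobi unitary ensemble~\cite{Col}. The centered counting function of that ensemble has size $\sqrt{\log N}$ at a bulk point, and its maximum has size $\log N$~\cite{DL}. In the regular bulk, mesoscopic linear statistics of $H$, such as $N\eta\Im m_H$, have fluctuations of order one~\cite{BSX}.
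\end{remark}

\begin{remark}
We do not optimize the constants, and we do not estimate individual entries of $G$ as in~\cite{BES2}. Corollary~\ref{cor:rigid} also allows $O(\log N)$ eigenvalues outside the support. At regular edges these are excluded in~\cite{BES4}.
\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:stab} we move the problem to the unit disc, reduce both theorems to Proposition~\ref{prop:main}, and prove the stability lemma. Section~\ref{sec:step} analyzes the removal of one column. In Section~\ref{sec:sup} we prove the uniform bound~\eqref{eq:sup}. In Section~\ref{sec:local} we prove Theorem~\ref{thm:local} and~\eqref{eq:point}.

\section{Stability of the subordination equations}\label{sec:stab}

\subsection{Pairs and their critical values}
A \emph{pair} $(a,b)$ of size $n$ consists of a matrix $a=\operatorname{diag}(a_1,\dots,a_n)$ with $|a_j|\le1$ and an $n\times n$ matrix $b$ with $\|b\|<1$. In the orthogonal case we also require $b=b^\top$. The pair is \emph{unimodular} if $|a_j|=1$ for all $j$. With $U$ Haar distributed of size $n$, define
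\begin{align*}
\ell&:=\Tr\log(1-aU^*bU),\\
\Lambda(s,t)&:=\Tr\log(1-sa)+\Tr\log(1-tb)-n\log(1-st),\qquad s\in\D,\ t\in\overline\D.
\end{align*}
The critical points of $\Lambda$ are the solutions of
\begin{equation}\label{eq:crit}
\tr\frac{a}{1-sa}=\frac{t}{1-st}\,,\qquad\tr\frac{b}{1-tb}=\frac{s}{1-st}\,.
\end{equation}

\begin{lemma}\label{lem:crit}
The system~\eqref{eq:crit} has exactly one solution in $\D\times\overline\D$. It satisfies $|s|\le\|b\|$, and it depends continuously on $a$ and holomorphically on $b$. Let $\Phi$ be the value of $\Lambda$ at this point. For any two pairs, possibly of different sizes, and any $h\in\R$,
\begin{equation}\label{eq:compare}
|\Im(\Phi'-\Phi)+h|\le\sup_{s,t}|\Im(\Lambda'-\Lambda)(s,t)+h|.
\end{equation}
\end{lemma}

\begin{proof}
The map $w\mapsto w/(1-sw)$ sends each disc $\{|w|\le R\}$, $R\le1$, onto a disc, which is convex. So the first equation in~\eqref{eq:crit} reads $t=S_a(s)$ with $S_a:\D\to\overline\D$ holomorphic. Likewise the second reads $s=S_b(t)$, with $|S_b|\le\|b\|$. Thus $S_b\circ S_a$ maps $\D$ into a compact subset of $\D$. It has a unique fixed point, at which its derivative has modulus less than one. The implicit function theorem gives the stated dependence.

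The same argument applies to $\Lambda_\nu:=(1-\nu)\Lambda+\nu\Lambda'$, $\nu\in[0,1]$, which has the same form with weighted eigenvalues. Its critical point $(s_\nu,t_\nu)$ is smooth in $\nu$. Hence its critical value has derivative $(\Lambda'-\Lambda)(s_\nu,t_\nu)$, and we integrate over $\nu$.
\end{proof}

The object of study is the random variable
\[
X=X(a,b):=\Im(\ell-\Phi).
\]
Since $|\Im\log(1-w)|\le\pi/2$ on $\D$, we have $|X|\le2\pi n$. For $\sigma\in\D$ we define the \emph{$\sigma$-transform} by
\[
\hat a:=\frac{a-\bar\sigma}{1-\sigma a},\qquad\hat b:=\frac{b-\sigma}{1-\bar\sigma b},\qquad
\hat s:=\frac{s-\sigma}{1-\bar\sigma s},\qquad\hat t:=\frac{t-\bar\sigma}{1-\sigma t}.
\]

\begin{lemma}\label{lem:inv}
Changing one entry of $a$ changes $X$ by at most $2\pi$. The $\sigma$-transform maps the critical point of $(a,b)$ to that of $(\hat a,\hat b)$, and $X(\hat a,\hat b)=X(a,b)$.
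\end{lemma}

\begin{proof}
The function $\ee^\ell$ is affine in $a_j$ and has no zero in $\overline\D$. So $\ell=\mathrm{const}+\log(1-a_jw)$ for some $w\in\D$, and $\Im\ell$ changes by at most $\pi$. By~\eqref{eq:compare} the same holds for $\Im\Phi$.

Next, $1-\hat a\hat b=(1-|\sigma|^2)(1-\sigma a)^{-1}(1-ab)(1-\bar\sigma b)^{-1}$. Apply this identity to $\ell$ and to the three terms of $\Lambda$. Both $\hat\ell-\ell$ and $\hat\Lambda(\hat s,\hat t)-\Lambda(s,t)$ equal
\[
n\log(1-|\sigma|^2)-\Tr\log(1-\sigma a)-\Tr\log(1-\bar\sigma b).\qedhere
\]
\end{proof}

\subsection{Reduction to pairs}
The rest of the paper is devoted to the following estimates.

\begin{proposition}\label{prop:main}
Let $(a,b)$ be a unimodular pair of size $n\ge2$, and let $\xi\ge0$.
\begin{itemize}
\item[$(i)$] $\E\,\ee^{c|X|}\le n^C$.
\item[$(ii)$] $\P(|X|>\xi\sqrt{\log n})\le C\ee^{-c\xi}$.
\item[$(iii)$] Let $(a,b(\zeta))$, $\zeta\in\D$, be unimodular pairs with $b(\zeta)$ holomorphic. Then, for $|\zeta|\le1/2$,
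\[
\P\big(|X(a,b(\zeta))-X(a,b(0))|>\xi\big)\le C\ee^{-c\xi}.
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:rate}]
We may take $B$ diagonal. In the orthogonal case we may replace $D$ by $(D+D^\top)/2$. The Cayley transform $\mathfrak c(S):=(S-\ii)(S+\ii)^{-1}$ satisfies
\[
1-\mathfrak c(S)\mathfrak c(S')=2\ii\,(S+\ii)^{-1}(S+S')(S'+\ii)^{-1}.
\]
Put $a:=\mathfrak c(-B)$ and $b(\zeta):=\mathfrak c(z-A-\zeta\eta D)$. These are unimodular pairs, because $z-A-\zeta\eta D$ has positive imaginary part for $\zeta\in\D$. Write $s=\mathfrak c(\alpha)$ and $t=\mathfrak c(\beta)$. Then
\begin{align*}
\ell&=\Tr\log(z-H-\zeta\eta D)+\Theta,\\
\Lambda&=\Tr\log(\alpha-B)+\Tr\log(\beta+z-A-\zeta\eta D)-N\log(\alpha+\beta)+\Theta,
\end{align*}
with the same $\Theta$, which does not depend on $\alpha,\beta$. By~\eqref{eq:sub}, the critical point for $\zeta=0$ is $\alpha=\omega_A(z)$, $\beta=\omega_B(z)-z$.

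The function $f(\zeta):=\ell-\Phi$ is holomorphic. To differentiate a critical value we may hold the critical point fixed. This gives
\[
f'(0)=\eta\Tr D\big(G(z)-(A-\omega_B(z))^{-1}\big).
\]
By the Schwarz formula, $|f'(0)|$ is at most four times the mean of $|\Im f(\zeta)-\Im f(0)|$ over $|\zeta|=1/2$. Part $(iii)$ and Jensen's inequality give $\E\,\ee^{c|f'(0)|}\le C$. This is Theorem~\ref{thm:local}.

Now let $\zeta=0$. The $z$-derivative of $\Phi-\Theta$ is $-Nm_{\mu_A\boxplus\mu_B}(z)$, and $\Phi-\Theta-N\log z\to0$ as $z\to\ii\infty$. Therefore
\[
X=N\int_\R\arg(z-x)\,\dd(\mu_H-\mu_A\boxplus\mu_B)(x).
\]
Take $z=E\pm\sqrt\eta+\ii\eta$ and let $\eta\downarrow0$. Then $X$ tends to $\pi N(F-F_H)(E)$ for the sign $+$, and to $\pi N(F-F_H)(E-)$ for the sign $-$. By Fatou's lemma both limits obey $(i)$ and $(ii)$. This proves~\eqref{eq:point}. By monotonicity, $\sup|F_H-F|$ exceeds the largest of the $2N$ values $|F_H-F|(\gamma_j)$, $|F_H-F|(\gamma_j-)$ by at most $1/N$. A union bound using $(i)$ gives~\eqref{eq:sup}.
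\end{proof}

\subsection{Prepared pairs and backward stability}
Let $K$ be a large absolute integer, to be fixed in Section~\ref{sec:local}. From now on $C$ and $c$ do not depend on $K$, and we write $C_K$ for constants that do.

A pair of size $n\ge2K$ is \emph{prepared} if $K$ entries of $a$, called \emph{reserved}, equal a common value $a_*$ with $|a_*|\le1/2$, and all other entries have modulus one. For such a pair define
\begin{gather*}
t:=\tr a,\qquad\rho:=1-|t|^2,\qquad M:=n\rho,\qquad y:=b(1-tb)^{-1},\\
\epsilon:=\tr y,\qquad Y:=M\epsilon,\qquad p:=\rho\tr y^2,\qquad\chi:=\rho\tr y^*y.
\end{gather*}
Since $|t|\le1-K/(2n)$, we have
\begin{equation}\label{eq:M}
K/2\le M\le n,\qquad\sum_j|a_j-t|^2\le M.
\end{equation}
The point $(0,t)$ solves the first equation in~\eqref{eq:crit}. It solves the second exactly when $Y=0$. Thus $Y$ measures the error in the subordination equations.

We also need $Q:=\rho y-\bar t$ and
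\[
\cD:=(1-\bar tb^*)^{-1}(1-b^*b)(1-tb)^{-1}=1+ty+\bar ty^*-\rho y^*y,\qquad\delta:=\tr\cD.
\]
Then $1-Q^*Q=\rho\cD\ge0$. Consequently
\begin{equation}\label{eq:ward}
\|Q\|\le1,\qquad\|y\|\le2/\rho,\qquad0\le\cD\le1/\rho,\qquad|p|\le\chi=1+2\Re(t\epsilon)-\delta.
\end{equation}

\begin{lemma}[Preparation]\label{lem:prep}
Take a unimodular pair of size $n\ge2K$ and any $K$ indices. There is $\sigma\in\D$ such that setting these $K$ entries to $\bar\sigma$ and then applying the $\sigma$-transform yields a prepared pair with $a_*=0$ and $Y=0$. This changes $X$ by at most $2\pi K$.
\end{lemma}

\begin{proof}
Let $s(\sigma)$ be the first coordinate of the critical point when the $K$ entries equal $\bar\sigma$. It is a continuous map of $\overline\D$ into $\D$, so it has a fixed point $\sigma$ by Brouwer's theorem. After the $\sigma$-transform we have $a_*=0$ and $s=0$. The last claim follows from Lemma~\ref{lem:inv}.
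\end{proof}

\begin{lemma}[Backward stability]\label{lem:stab}
If a prepared pair has $|Y|\le1$, then $|\Im(\Phi-\Lambda(0,t))|\le CK$.
\end{lemma}

\begin{proof}
We have $|\epsilon|\le1/M\le2/K$. Put $s:=\epsilon/(1+t\epsilon)$, so that $(s,t)$ solves the second equation in~\eqref{eq:crit}. Note that $1-sa_j=(1-st)(1-\epsilon(a_j-t))$. Hence the first equation is equivalent to
\[
\sum_j\phi(a_j-t)=0,\qquad\phi(x):=\frac{x}{1-\epsilon x}.
\]
As $\sum_j(a_j-t)=0$, \eqref{eq:M} shows that this sum has modulus at most $2|\epsilon|M\le2$. The M\"obius map $\phi$ is close to the identity. So we can make the sum vanish by moving $a_*$ by $O(1/K)$, keeping $s$ and $t$ fixed.

The point $(s,t)$ is then exactly critical for the new pair. The move changes $\Im\Lambda$ by at most $\pi K$, and hence also $\Im\Phi$, by~\eqref{eq:compare}. So $|\Im(\Phi-\Lambda(s,t))|\le2\pi K$ for the original pair. Finally,
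\[
\Lambda(s,t)-\Lambda(0,t)=\sum_j\log(1-\epsilon(a_j-t))=O(|\epsilon|^2M)=O(1).\qedhere
\]
\end{proof}

\section{Elimination of one column}\label{sec:step}

\subsection{Schur complements}
Let $(a,b)$ be a pair and $j$ an index. Put $u:=Ue_j$ and $P:=1-uu^*$. Let $a^+$ be $a$ with the entry $a_j$ deleted, and let
\[
b^+:=P\Big(b+\frac{a_j\,buu^*b}{1-a_jb_u}\Big)P\qquad\text{on }u^\perp.
\]
Equivalently, for $f,f'\in u^\perp$,
\begin{equation}\label{eq:graph}
b^+f=f'\quad\Longleftrightarrow\quad b(f+a_j\nu u)=f'+\nu u\ \text{ for some }\nu\in\C.
\end{equation}
This shows that $\|b^+\|<1$. It also shows that elimination commutes with the $\sigma$-transform, since $bf=f'$ is equivalent to $\hat b(f-\bar\sigma f')=f'-\sigma f$. Clearly $b^+$ is holomorphic in $b$, and it is symmetric in the orthogonal case.

The vector $u$ is uniform on the sphere. Given $u$, the other columns of $U$ form a uniformly distributed orthonormal basis of $u^\perp$. So $(a^+,b^+)$ is a pair of size $n-1$ with its own Haar matrix. A superscript $+$ will denote quantities attached to this pair, and $\Delta Z:=Z^+-Z$.

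The Schur complement formula gives
\begin{equation}\label{eq:ell}
\ell=\log(1-a_jb_u)+\ell^+.
\end{equation}
For $\tau\in\overline\D$, compute $\det(1-(\tau P+a_juu^*)b)$ once by a Schur complement and once as a rank one perturbation. This gives
\begin{equation}\label{eq:rank}
\log(1-a_jb_u)+\Tr\log(1-\tau b^+)=\Tr\log(1-\tau b)+\log\Big(1-(a_j-\tau)\Big(\frac b{1-\tau b}\Big)_u\Big).
\end{equation}
The last branch is indeed principal. Its argument is affine in $a_j$, has no zero in $\overline\D$, and equals $1$ at $a_j=\tau$. By~\eqref{eq:rank}, $|\Im(\log(1-a_jb_u)+\Lambda^+-\Lambda)|\le2\pi$ everywhere. Now~\eqref{eq:compare} and~\eqref{eq:ell} show that
\begin{equation}\label{eq:jump}
X-X^+\ \text{ is determined by $j$ and $u$,}\qquad|X-X^+|\le2\pi.
\end{equation}
This also holds for $n=1$, with $X^+:=0$.

When we iterate, a subscript $k$ denotes the value after $k$ eliminations, and $\mathcal F_k$ is generated by the first $k$ indices and columns.

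\subsection{Expansion of one step}
Let the pair be prepared, with $n>2K$. We choose $j$ uniformly among the non-reserved indices, independently of $U$, so the new pair is prepared too. We write $\E_j$ for the average over $j$, and $\E_u$ for the average over $u$ with $j$ fixed. Set
\[
x:=a_j-t,\qquad r:=\frac{|x|^2}M,\qquad J:=\log(1-a_jb_u)+\Lambda^+(0,t^+)-\Lambda(0,t).
\]
From $|a_j|=1$ and $t^+=t-x/(n-1)$ we get
\begin{equation}\label{eq:x}
\rho=|x|^2+t\bar x+\bar tx,\qquad\frac\rho2\le|x|\le2,\qquad M^+=M\Big(1-\frac n{n-1}r\Big).
\end{equation}
In particular $1/n\le2|x|/M$, which we use repeatedly. Since $\sum_j(a_j-t)=0$,
\begin{equation}\label{eq:avg}
\E_jx=O(K/n),\qquad\E_j|x|^2=\rho\,(1+O(K/M)),\qquad\E_jr\le C/n.
\end{equation}
By~\eqref{eq:x}, $\Delta M^{-\nu}\ge\nu rM^{-\nu}$ and $-\Delta\log M\ge r$. So along any sequence of eliminations from size $n$ down to size at least $2K$,
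\begin{equation}\label{eq:clock}
\sum_kr_kM_k^{-\nu}\le\nu^{-1}(K/2)^{-\nu}\quad(\nu>0),\qquad\sum_kr_k\le\log n.
\end{equation}
If $Y_0=0$, then $\Phi_0=\Lambda_0(0,t_0)$, and~\eqref{eq:ell} gives
\begin{equation}\label{eq:tele}
X_0=\Im\sum_{l<k}J_l+\Im\big(\ell_k-\Lambda_k(0,t_k)\big).
\end{equation}

Put $\vartheta:=0$ in the unitary case and $\vartheta:=1$ in the orthogonal case. We recall the standard estimates for quadratic forms, which follow by writing a Gaussian vector as its length times $u$. For any matrix $S$ we have $\E_uS_u^\circ=0$, and
\begin{equation}\label{eq:quad}
\|S_u^\circ\|_{L^m}\le C_m\Big(\frac{\tr S^*S}n\Big)^{1/2},\qquad
\E_uS_u^\circ S_u'^\circ=\frac{1+\vartheta}{n+1+\vartheta}\,(\tr SS'-\tr S\tr S').
\end{equation}
In the orthogonal case the second formula requires $S,S'$ to be symmetric.

We call $R$ \emph{negligible} if $|\E_uR|+\E_u|R|^2\le CrM^{-1/2}$. We write $Z\simeq Z'$ if $Z-Z'$ is negligible.

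\begin{lemma}\label{lem:step}
Assume that $|Y|\le M^{1/4}$, and put $T:=x(\rho y^2-p)+(px^2-\rho)y$. Then $|\Delta Y|\le C$, and
\begin{align}
\Im J&\simeq-\Im\Big(x\,y_u^\circ+\frac{\vartheta}{2n}x^2\tr y^2\Big),\label{eq:J}\\
\Delta Y&\simeq\frac{px^2-|x|^2}M\,Y+T_u^\circ+\frac{\vartheta x}n\tr yT,\label{eq:Y}\\
\Delta p&\simeq\frac{px^2-|x|^2}M\,p,\qquad\Delta\chi\simeq-r\chi(1-\chi).\label{eq:p}
\end{align}
\end{lemma}

\begin{proof}
{\it Step 1. Exact formulas.} Put
\[
\tx:=a_j-t^+=\frac n{n-1}x,\qquad\ty:=\frac b{1-t^+b},\qquad w:=\tx\ty,\qquad g:=\frac{\tx}{1-w_u}.
\]
The relation $bf=f'$ is equivalent to $\ty(f-t^+f')=f'$. So, by~\eqref{eq:graph}, $y^+$ is obtained from $(\tx,\ty)$ as $b^+$ is from $(a_j,b)$. Using also $t=t^++\tx/n$ and~\eqref{eq:rank}, we find
\begin{equation}\label{eq:exact}
y=\frac{\ty}{1-w/n},\qquad y^+=P(\ty+g\,\ty uu^*\ty)P,\qquad J=\log(1-w_u)-\Tr\log\Big(1-\frac wn\Big).
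\end{equation}

{\it Step 2. Bookkeeping.} We have $|\epsilon|\le M^{-3/4}$, so $\chi\le2$. Also $\ty=y(1+\tx y/n)^{-1}$ with $\|\tx y/n\|\le C|x|/M$. Hence $\|\ty\|\le C/\rho$, $\tr\ty^*\ty\le C/\rho$, and
\begin{equation}\label{eq:tr}
\tr\ty=\epsilon-px/M+O(r/M).
\end{equation}
Let $W$ be a product of $m\le3$ factors $\ty$ or $\ty^*$. Then $\rho^{m-1}|\tr W|\le C$ and $\tr W^*W\le C\rho^{1-2m}$. Replacing $\ty$ by $y$ changes $\rho^{m-1}\tr W$ by $O(|x|/M)$. It changes $\rho^{m-1}W_u^\circ$ by a centered variable of $L^2$ norm $O(M^{-3/2})$. Define
\[
\Xi:=M^{-1/2}+\sum_W\rho^{m-1}|W_u^\circ|.
\]
Then $|\ty_u|\le C\Xi$. By~\eqref{eq:quad}, $\Xi$ is $O(M^{-1/2})$ in every fixed $L^q$. The following terms are therefore negligible:
\begin{itemize}
\item[(N1)] any term bounded by $C|x|^2\Xi^3(1+\Xi)^C$, in particular $O(r\Xi)$ and $O(rM^{-1/2})$;
\item[(N2)] any centered term of $L^2$ norm $O(|x|/M)$.
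\end{itemize}

The matrix $y^+-\ty$ has rank at most three and norm $O(1/\rho)$. With~\eqref{eq:x} and~\eqref{eq:tr} this gives $|\Delta Y|\le C$. Then $\Delta p$ and $\Delta\chi$ are bounded by~\eqref{eq:ward}, and $\Im J$ is bounded by~\eqref{eq:exact}.

On the event $|w_u|>1/2$ we have $|x|\Xi\ge c$, hence $|x|^2\Xi^3\ge c$. There the left sides of \eqref{eq:J}--\eqref{eq:p}, and all the polynomial terms below, are of type (N1). We may thus expand in powers of $w_u$, with the remainder bounds valid for $|w_u|\le1/2$.

{\it Step 3. Proof of~\eqref{eq:J}.} By~\eqref{eq:exact},
\[
J=-w_u^\circ-\tfrac12w_u^2+\tfrac1{2n}\tr w^2+O(|x|^3\Xi^3).
\]
We have $\tr w=O(|x|M^{-3/4})$. So $w_u^2\simeq(w_u^\circ)^2\simeq\frac{1+\vartheta}n\tr w^2$, by (N1), (N2) and~\eqref{eq:quad}. Replacing $w$ by $xy$ produces only negligible terms.

{\it Step 4. Proof of~\eqref{eq:Y}.} Put $q:=\rho^2\tr y^3$. By~\eqref{eq:exact},
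\begin{align*}
\Tr y^+&=\Tr\ty-\ty_u+g\big((\ty^2)_u-\ty_u^2\big),\\
\rho\Tr y&=\rho\Tr\ty+\tx\rho\tr\ty^2+qx^2/M+O(r/M).
\end{align*}
Insert $g=\tx+\tx^2\ty_u+\tx^3\ty_u^2+O(|x|^4\Xi^3)$. Up to terms (N1),
\[
\rho(\Tr y^+-\Tr y+\epsilon)=\tx\rho(\ty^2)_u^\circ-\rho(\ty_u-\epsilon)+\tx^2\ty_u\,\rho(\ty^2)_u+(px^3-\rho x)\ty_u^2-\frac{qx^2}M.
\]
By~\eqref{eq:quad} and~\eqref{eq:tr}, the first four terms on the right satisfy
\begin{align*}
\tx\rho(\ty^2)_u^\circ&\simeq x\rho(y^2)_u^\circ,\\
-\rho(\ty_u-\epsilon)&\simeq-\rho y_u^\circ+\rho px/M,\\
\tx^2\ty_u\,\rho(\ty^2)_u&\simeq px^2(\epsilon-px/M+y_u^\circ)+(1+\vartheta)qx^2/M,\\
(px^3-\rho x)\ty_u^2&\simeq(1+\vartheta)(px^3-\rho x)p/M.
\end{align*}
Adding up, we obtain
\[
\rho(\Tr y^+-\Tr y+\epsilon)\simeq T_u^\circ+px^2\epsilon+\frac{\vartheta x}M(qx+p^2x^2-\rho p)\simeq T_u^\circ+px^2\epsilon+\frac{\vartheta x}n\tr yT.
\]
Finally, $\Delta Y=\epsilon\Delta M+\rho^+(\Tr y^+-\Tr y+\epsilon)$. Here $\epsilon\Delta M\simeq-|x|^2\epsilon$ and $\rho^+=\rho(1+O(|x|/M))$. This gives~\eqref{eq:Y}.

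{\it Step 5. Proof of~\eqref{eq:p}.} Let $\sharp$ stand either for no operation or for the adjoint. Then $\varphi:=\rho\tr y^\sharp y$ is $p$ or $\chi$, respectively. By~\eqref{eq:exact},
\begin{align*}
\Tr y^{+\sharp}y^+&=\Tr P\ty^\sharp P\ty+g(\ty P\ty^\sharp P\ty)_u+g^\sharp(\ty^\sharp P\ty P\ty^\sharp)_u+gg^\sharp(\ty^\sharp P\ty)_u(\ty P\ty^\sharp)_u,\\
\Tr y^\sharp y&=\Tr\ty^\sharp\ty+\tx\tr\ty^\sharp\ty^2+\tx^\sharp\tr(\ty^\sharp)^2\ty+O\big(|x|^2/(n\rho^3)\big).
\end{align*}
Subtract, multiply by $\rho/n=\rho^2/M$, and expand $P=1-uu^*$. Every term with a factor $\ty_u$ or $\ty_u^\sharp$ is $O(r\Xi(1+\Xi)^C)$, hence of type (N1). So is the error made in replacing $g$ by $\tx$. The terms linear in $\tx$ and $\tx^\sharp$ then combine to centered terms of type (N2). What remains is
\[
\frac\rho n\big(\Tr y^{+\sharp}y^+-\Tr y^\sharp y\big)\simeq-\frac{2\varphi}n+\frac{xx^\sharp\varphi^2}M.
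\]
By~\eqref{eq:x}, $\frac{\rho^+}{n-1}=\frac\rho n\big(1+\frac2n-r+O(r/M)\big)$. Hence $\Delta\varphi\simeq(xx^\sharp\varphi-|x|^2)\varphi/M$, which is~\eqref{eq:p}.
\end{proof}

The next lemma shows that the noise in~\eqref{eq:Y} is small whenever the damping is. Put
\[
\kappa:=2\big(1-\Re(px/\bar x)\big),\qquad\hk:=\kappa+M^{-1/4},
\]
so that $\Re(px^2-|x|^2)/M=-r\kappa/2$.

\begin{lemma}\label{lem:noise}
If $|Y|\le M^{1/4}$, then $|px/\bar x-1|^2\le\hk$ and $\rho\tr T^*T\le C|x|^2\hk$.
\end{lemma}

\begin{proof}
We have $|p|\le\chi\le1+2|\epsilon|$ and $\kappa\ge2(1-|p|)\ge1-|p|^2$. The first claim follows from $|px/\bar x-1|^2=\kappa-(1-|p|^2)$.

For the second, use $y^*Q=1+ty-\cD$ to write
\[
\rho y^2=yQ+\bar ty=p+(\bar t+pt)y+(y-py^*)Q-p\cD.
\]
By~\eqref{eq:x}, $x(\bar t+pt)+px^2-\rho=a_j(px-\bar x)$. Therefore
\[
T=a_j(px-\bar x)\,y+x(y-py^*)Q-xp\cD.
\]
The first term is controlled by the first claim. For the other two, \eqref{eq:ward} gives $\|Q\|\le1$ and
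\begin{gather*}
\rho\tr(y-py^*)^*(y-py^*)=\chi(1+|p|^2)-2|p|^2\le1-|p|^2+C|\epsilon|\le\hk,\\
\rho\tr\cD^2\le\delta\le1-|p|+2|\epsilon|\le\hk.\qedhere
\end{gather*}
\end{proof}

We will sum increments with the following elementary bound. If $Z_k$ is $\mathcal F_{k+1}$-measurable and $\tau$ is a bounded stopping time, then
\begin{equation}\label{eq:doob}
\E\Big|\sum_{k<\tau}Z_k\Big|\le\E\sum_{k<\tau}\big|\E(Z_k|\mathcal F_k)\big|+\Big(\E\sum_{k<\tau}|Z_k|^2\Big)^{1/2}.
\end{equation}

\section{Proof of the uniform bound}\label{sec:sup}

We first show that a fixed fraction of the columns can be removed at bounded cost, with probability at least one half.

\begin{lemma}\label{lem:epoch}
There are $c_0\in(0,1/4)$ and $n_0=n_0(K)$ with the following property. For every unimodular pair of size $n\ge n_0$ there is a random order of elimination, and a stopping time $\tau\le m:=\lceil c_0n\rceil$, such that $|X_0-X_\tau|\le CK$ surely and $\P(\tau=m)\ge1/2$.
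\end{lemma}

\begin{proof}
Prepare the pair by Lemma~\ref{lem:prep}, and eliminate non-reserved indices in random order. Elimination commutes with the $\sigma$-transform. So, by Lemma~\ref{lem:inv}, the values $X_k$ for the original and the prepared pair differ by at most $2\pi K$ for every $k\le m$. It suffices to treat the prepared pair.

Let $\tau$ be the first $k$ such that $|Y_k|>1$, or $|\Im\sum_{l<k}J_l|>1$, or $k=m$. Then $\tau\ge1$. For $k<\tau$, \eqref{eq:tele} and Lemma~\ref{lem:stab} give $|X_0-X_k|\le CK$. By~\eqref{eq:jump} the same bound holds for $k=\tau$.

Before time $\tau$, Lemmas~\ref{lem:step} and~\ref{lem:noise} bound the conditional means and second moments of $\Delta Y$ and $\Im J$ by $C\E_jr$. This is at most $C/n$ by~\eqref{eq:avg}. So~\eqref{eq:doob} yields
\[
\P(\tau<m)\le\E|Y_\tau|+\E\Big|\Im\sum_{l<\tau}J_l\Big|\le C\sqrt{m/n}.
\]
This is at most $1/2$ if $c_0$ is small and $n_0$ is large.
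\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}$(i)$]
Let $CK$ be the bound in Lemma~\ref{lem:epoch}, and define $\nu$ by $\ee^{\nu CK}=3/2$. Let $f(n)$ be the supremum of $\E\,\ee^{\nu|X|}$ over all unimodular pairs of size at most $n$. It is finite and nondecreasing in $n$. Put $n':=\lfloor(1-c_0)n\rfloor$. Conditioning on $\mathcal F_\tau$ in Lemma~\ref{lem:epoch} gives, for $n\ge2n_0$,
\[
f(n)\le\tfrac32\big(\tfrac12f(n')+\tfrac12f(n)\big).
\]
Hence $f(n)\le3f(n')$. After $O(\log n)$ iterations we get $f(n)\le C_Kn^C$. Since $K$ is absolute, this is the claim.
\end{proof}

\section{Proof of the local law}\label{sec:local}

\subsection{Outline of proof}
The argument of Section~\ref{sec:sup} loses a constant on each of $\log n$ scales. To avoid this we run the elimination to the end without restarting. We show that $Y$ stays small with high probability, and that the increments $J$ for two nearby values of $\zeta$ almost cancel. This proves parts $(ii)$ and $(iii)$ of Proposition~\ref{prop:main} with probability $3/4$. As these bounds hold for \emph{every} pair, a stopping time argument upgrades them to exponential tails.

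\subsection{Control of the whole elimination}
Start from a prepared pair of size $n>2K$ with $Y_0=0$. Let $\tau$ be the first time at which $|Y|>M^{1/4}$ or the size is $2K$. We drop the subscript $k$ inside sums.

\begin{lemma}\label{lem:lyap}
We have
\begin{equation}\label{eq:lyap}
\E\sum_{k<\tau}r\big(\chi\sqrt\delta+|p|^2\sqrt{\hk}\big)\le C,\qquad\P\big(|Y_\tau|>M_\tau^{1/4}\big)\le CK^{-1/8}.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1. The sums.} Let $(\theta,d)$ be either $(\chi,1-\chi)$ or $(|p|^2,\kappa)$. In both cases $1-\theta\le d\le C$, and~\eqref{eq:p} gives $\Delta\theta\simeq-rd\theta$. In particular $\E_u|\Delta\theta|^2\le CrM^{-1/2}$.

Put $V:=1-\theta+M^{-1/4}$. By~\eqref{eq:ward} and $|\Delta Y|\le C$ we have $\frac12M^{-1/4}\le V\le2$ and $0\le V-\Delta\theta\le V^+\le2$. Use the inequality $\sqrt{1+h}\ge1+\frac h2-\frac{h^2}2$, valid for $h\ge-1$. It gives
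\[
\E_u\Delta\sqrt V\ge\frac{rd\theta}{2\sqrt V}-CrM^{-1/2}V^{-3/2}\ge\frac12r\theta\sqrt{d+M^{-1/4}}-CrM^{-1/8}.
\]
In the last step we used $V\le d+M^{-1/4}$. Now sum over $k<\tau$ and use~\eqref{eq:clock}. Since $\delta\le1-\chi+M^{-1/4}$, this proves the first claim.

{\it Step 2. The size of $Y$.} The function $\langle Y\rangle:=(1+|Y|^2)^{1/2}$ has bounded Hessian. By Lemma~\ref{lem:noise},
\[
\E_u|T_u^\circ|^2\le Cr\hk,\qquad\Big|\frac xn\tr yT\Big|\le Cr\sqrt{\hk}.
\]
Moreover $|\kappa|\le\hk\le C$ and $\hk\ge\frac12M^{-1/4}$. Thus~\eqref{eq:Y} gives
\[
\E_u\Delta\langle Y\rangle\le-\tfrac12r\kappa\langle Y\rangle+Cr\sqrt{\hk},\qquad\E_u|\Delta\langle Y\rangle|^2\le Cr.
\]
Introduce the weight $\psi:=|p|^2+(1-4|p|^2)M^{-1/8}$. For large $K$ it satisfies $M^{-1/8}\le\psi\le|p|^2+M^{-1/8}$. Its increment is
\[
\Delta\psi=\big(1-4(M^+)^{-1/8}\big)\Delta|p|^2+(1-4|p|^2)\,\Delta M^{-1/8}.
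\]
Since $\kappa\ge-4|\epsilon|$, the first term has mean at most $CrM^{-1/2}$. The second term is nonpositive if $|p|\ge1/2$. If $|p|<1/2$ it is at most $\frac14rM^{-1/8}$, and then $\kappa\ge1$. In both cases
\[
\E_u\Delta\psi\le\tfrac12r\kappa\psi+CrM^{-1/2},\qquad\E_u|\Delta\psi|^2\le CrM^{-1/2}.
\]
The terms containing $\kappa$ cancel in the product. As $\langle Y\rangle\le2M^{1/4}$, the Cauchy--Schwarz inequality gives
\[
\E_u\Delta(\psi\langle Y\rangle)\le Cr|p|^2\sqrt{\hk}+CrM^{-1/8}.
\]
By Step~1 and~\eqref{eq:clock}, $\E\,\psi_\tau\langle Y_\tau\rangle\le C$. If $|Y_\tau|>M_\tau^{1/4}$, then $\psi_\tau\langle Y_\tau\rangle\ge(K/2)^{1/8}$. Markov's inequality finishes the proof.
\end{proof}

We now fix $K$ so large that all previous requirements hold and the probability in~\eqref{eq:lyap} is at most $1/16$. Outside that event the elimination reaches size $2K$, and~\eqref{eq:tele} gives
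\begin{equation}\label{eq:end}
\Big|X_0-\Im\sum_{k<\tau}J_k\Big|\le2\pi K.
\end{equation}

\subsection{Estimates with probability $3/4$}

\begin{lemma}\label{lem:const}
In the setting of Proposition~\ref{prop:main},
\[
\P\big(|X|>C_K\sqrt{\log n}\big)\le\tfrac14,\qquad\P\big(|X(a,b(\zeta))-X(a,b(0))|>C_K\big)\le\tfrac14.
\]
\end{lemma}

\begin{proof}
We may assume $n>2K$, since $|X|\le2\pi n$.

{\it Step 1. One pair.} Prepare the pair by Lemma~\ref{lem:prep}. By~\eqref{eq:J}, before time $\tau$,
\[
\E_u(\Im J)^2\le Cr,\qquad|\E_u\Im J|\le r\,|\Im(px/\bar x)|+CrM^{-1/2}.
\]
By Lemma~\ref{lem:noise}, and because $\hk\ge1$ when $|p|<1/2$,
\[
|\Im(px/\bar x)|^2\le\min(|p|^2,\hk)\le C|p|^2\sqrt{\hk}.
\]
Now~\eqref{eq:doob}, \eqref{eq:clock}, \eqref{eq:lyap} and the Cauchy--Schwarz inequality give $\E|\Im\sum_{k<\tau}J_k|\le C\sqrt{\log n}$. The first claim follows from~\eqref{eq:end} and Markov's inequality.

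{\it Step 2. Coupling two pairs.} Prepare $(a,b(0))$ by Lemma~\ref{lem:prep}, and apply the same change of entries and the same transform to the whole family. This changes the difference of the two values of $X$ by at most $4\pi K$. We keep the notation $(a,b(\cdot))$ and write $b=b(0)$.

The first coordinate $s(\cdot)$ of the critical point is a holomorphic self-map of $\D$ with $s(0)=0$. So $\sigma:=s(\zeta)$ satisfies $|\sigma|\le1/2$. Let $(a',b')$ be the $\sigma$-transform of $(a,b(\zeta))$. It is prepared, with $a_*'=-\bar\sigma$ and $Y'=0$. Primes refer to this pair.

We eliminate the same indices and columns in both pairs, up to the time $\tau\wedge\tau'$. At every step $b(\cdot)$ remains a holomorphic family of contractions, and $(a',b')$ remains the $\sigma$-transform of $(a,b(\zeta))$. We have
\[
2\rho=n^{-2}\sum_{j,l}\big(|a_j-a_l|^2+(1-|a_j|^2)+(1-|a_l|^2)\big),
\]
and the transform changes each term by a bounded factor. Hence $\rho\sim\rho'$ and $M\sim M'$.

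Regard $v:=xy$ and $v':=x'y'$ as matrix-valued functions of $j$, with inner product $\langle v,v'\rangle:=\E_j\tr v'^*v$ and norm $\|\cdot\|_2$. Put
\[
\Gamma:=\frac1n\big(\|v\|_2+\|v'\|_2\big)\|v-v'\|_2.
\]
By~\eqref{eq:J} and~\eqref{eq:quad}, the conditional mean and second moment of $\Im(J-J')$, given $\mathcal F_k$, are bounded in modulus by
\begin{equation}\label{eq:diff}
C\Gamma+C\,\E_j\big(rM^{-1/2}+r'M'^{-1/2}\big).
\end{equation}

{\it Step 3. A Ward identity for two points.} Since $|a_j|=1$, we have $(a_j-\bar\sigma)(\overline{a_j'}+\sigma)=1-|\sigma|^2$. Averaging over $j$ and using~\eqref{eq:avg}, we get
\[
\E_jx\bar x'=\Omega+O(K/n),\qquad\Omega:=1-|\sigma|^2-(t-\bar\sigma)(\bar t'+\sigma).
\]
Let $R:=(1-tb)^{-1}$ and $R':=(1+\bar\sigma b')(1-t'b')^{-1}$. Then
\[
R=1+ty,\qquad bR=y,\qquad R'=1+(t'+\bar\sigma)y',\qquad b(\zeta)R'=\sigma+(1+\sigma t')y'.
\]
Multiplying out gives
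\[
R'^*(1-b(\zeta)^*b)R=1+(t-\bar\sigma)y+(\bar t'+\sigma)y'^*-\Omega\,y'^*y.
\]
Also $R^*(1-b^*b)R=\cD$ and $R'^*(1-b(\zeta)^*b(\zeta))R'=(1-|\sigma|^2)\cD'$.

By Pick's theorem~\cite{AM}, the kernel $(1-b(\zeta_1)^*b(\zeta_2))/(1-\bar\zeta_1\zeta_2)$ is positive semidefinite for any holomorphic family of contractions. Hence
\[
|\tr R'^*(1-b(\zeta)^*b)R|^2\le\frac{\delta\delta'}{1-|\zeta|^2}\le4\delta\delta'.
\]
Put $e:=\sqrt{K/M}$, so that $e\sim e'$. We have $|\epsilon|+|\epsilon'|\le Ce$ and $|\tr y'^*y|\le C/\rho$. Combining these facts with~\eqref{eq:avg} and~\eqref{eq:ward}, we obtain
\begin{equation}\label{eq:two}
|1-\langle v,v'\rangle|\le2\sqrt{\delta\delta'}+Ce,\qquad\|v\|_2^2=\chi\,(1+O(e))=1-\delta+O(e).
\end{equation}
The second formula also holds with primes.

{\it Step 4. Summation.} We claim that
\begin{equation}\label{eq:Gamma}
\Gamma\le C\,\E_j\Big[r\big(\chi\sqrt\delta+\sqrt e\big)+r'\big(\chi'\sqrt{\delta'}+\sqrt{e'}\big)\Big].
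\end{equation}
We always have
\begin{equation}\label{eq:crude}
\Gamma\le\frac2n\big(\|v\|_2^2+\|v'\|_2^2\big)=2\,\E_j(r\chi+r'\chi').
\end{equation}
This proves~\eqref{eq:Gamma} if $e\ge c_1$, for a small absolute constant $c_1$. So let $e<c_1$. Then $\E_jr\sim\E_jr'\sim1/n$ by~\eqref{eq:avg}.

If $\chi,\chi'\ge1/2$, then~\eqref{eq:two} gives $\|v-v'\|_2^2\le C(\delta+\delta'+e)$, and~\eqref{eq:Gamma} follows. If one of $\chi,\chi'$ is less than $1/2$, then $|\langle v,v'\rangle|\le3/4$. Now~\eqref{eq:two} forces $\delta\delta'\ge c$. Since $\delta,\delta'\le2$, both are bounded below, and~\eqref{eq:Gamma} follows from~\eqref{eq:crude}. This proves the claim.

By~\eqref{eq:clock} with $\nu=1/4$ we have $\sum r\sqrt e\le C$, and likewise with primes. Together with Lemma~\ref{lem:lyap}, this shows that the expected sum of~\eqref{eq:diff} over $k<\tau\wedge\tau'$ is at most $C$. So~\eqref{eq:doob} gives
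\[
\E\Big|\sum_{k<\tau\wedge\tau'}\Im(J_k-J_k')\Big|\le C.
\]
With probability at least $7/8$, both eliminations reach size $2K$ and~\eqref{eq:end} holds for both. Markov's inequality gives the second claim.
\end{proof}

\subsection{Exponential tails}

\begin{lemma}\label{lem:JN}
Let $W_0,\dots,W_n$ be random variables with $W_n=0$. Suppose that, for all $k$, the difference $W_0-W_k$ is $\mathcal F_k$-measurable, $|W_{k+1}-W_k|\le L$, and $\P(|W_k|>L\,|\,\mathcal F_k)\le1/4$. Then $\P(|W_0|>3mL)\le3^{-m}$ for every integer $m\ge0$.
\end{lemma}

\begin{proof}
Put $\tau_0:=0$. Let $\tau_{m+1}$ be the first $k>\tau_m$ with $|W_k-W_{\tau_m}|>2L$, or $\infty$ if there is none. These are stopping times. If $\tau_{m+1}<\infty$ and $|W_{\tau_{m+1}}|\le L$, then $|W_{\tau_m}|>L$. Hence
\[
\tfrac34\,\P(\tau_{m+1}<\infty)\le\tfrac14\,\P(\tau_m<\infty),
\]
and so $\P(\tau_m<\infty)\le3^{-m}$. On the event $\tau_m=\infty$ we have $|W_0|\le3mL$.
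\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}$(ii)$ and $(iii)$]
Eliminate all $n$ indices of the given unimodular pair, in a fixed order. For $(ii)$ take $W_k:=X_k$ and $L:=C_K\sqrt{\log n}$. For $(iii)$ take $W_k:=X(a^{(k)},b^{(k)}(\zeta))-X(a^{(k)},b^{(k)}(0))$ and $L:=C_K$, where $(a^{(k)},b^{(k)}(\cdot))$ is the family after $k$ eliminations.

The first two hypotheses of Lemma~\ref{lem:JN} hold by~\eqref{eq:jump}. The third is Lemma~\ref{lem:const}, applied conditionally on $\mathcal F_k$ to the remaining pair or family; it is trivial when the remaining size is at most one. Since $K$ is an absolute constant, Lemma~\ref{lem:JN} gives both claims. This completes the proof of Proposition~\ref{prop:main}, and hence of Theorems~\ref{thm:local} and~\ref{thm:rate}.
\end{proof}

\end{document}
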